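\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathbb G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\X}{\mathsf X}
\newcommand{\Y}{\mathsf Y}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ket}[1]{|#1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Quantum query lower bounds for log-concave sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A classical sample from a well-conditioned log-concave distribution on $\R^d$ costs $d^{o(1)}$ queries. We prove lower bounds for quantum algorithms that query the potential and its gradient in superposition. Already at condition number $2$: (1) preparing the coherent state $\sum_x\sqrt{\pi(x)}\,\ket x$ requires $\widetilde\Omega(d^{1/5})$ queries; (2) estimating the normalizing constant within a factor of $2$ requires $\widetilde\Omega(d^{1/5})$ queries; and (3) producing a classical sample requires $\exp(\Omega(\sqrt{\log d/\log\log d}))$ queries, which matches the classical complexity up to a $\log\log d$ factor in the exponent. All three follow from one reduction. It replaces an adaptive quantum algorithm that queries a rotation-invariant Gaussian field by a non-adaptive one whose query points are complex unit vectors.
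\end{abstract}

\tableofcontents

\section{Introduction}

We consider a density $\pi\propto\exp(-V)$ on $\R^d$, where $V$ is strongly convex, smooth, and minimized at the origin. An algorithm has query access to $V$ and $\nabla V$. Chewi, de Dios Pont, Li, Lu and Narayanan~\cite{CDLLN} proved the first lower bounds for sampling from $\pi$ that grow with $d$. Their main tool reduces adaptive algorithms for Gaussian targets to non-adaptive block Krylov methods.

At constant condition number, the classical picture is now nearly complete. The complexity is subpolynomial~\cite{OpenAI} and superpolylogarithmic~\cite{ZS}. Zou and Wang~\cite{ZW} place it between
\begin{equation}\label{eq:classical}
\exp\bigl(c\sqrt{\log d/\log\log d}\,\bigr)\qquad\text{and}\qquad\exp\bigl(C\sqrt{\log d\,\log\log d}\,\bigr).
\end{equation}

Much less is known about quantum algorithms. Here there is a second notion of sampling, namely preparing the \emph{coherent state} $\ket\pi=\sum_x\sqrt{\pi(x)}\,\ket x$~\cite{AT}. This is the primitive behind quantum simulated annealing and the quantum algorithms for partition functions built on it~\cite{WA,Mon}. At constant condition number, Childs, Li, Liu, Wang and Zhang~\cite{CLLWZ} prepare $\ket\pi$ with $\widetilde O(d)$ queries and estimate $Z=\int e^{-V}$ to relative error $\varepsilon$ with $\widetilde O(d^{4/3}/\varepsilon)$ queries. Their lower bound $\varepsilon^{-1+o(1)}$ does not involve $d$. We know of no earlier quantum lower bound at constant condition number that excludes $\operatorname{polylog}(d)$ queries for any of these tasks.

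Two questions follow from~\eqref{eq:classical}. Can the subpolynomial samplers be made coherent? Can a quantum computer sample with polylogarithmically many queries? The classical lower bounds do not answer them. They condition on the transcript of the algorithm, and a quantum algorithm has no transcript.

\subsection{Our contributions}

We answer both questions in the negative. All results hold at condition number $2$. The informal statements assume that oracle registers have $\operatorname{polylog}(d)$ bits per coordinate. The formal statements give the dependence on the precision.

\paragraph{Polynomial lower bounds.}
Coherent sampling has a polynomial dependence on the dimension.

\begin{theorem}[informal, see Theorem~\ref{thm:coherent}]\label{thm:i1}
Preparing $\ket\pi$ with constant fidelity, up to a global phase, requires $\widetilde\Omega(d^{1/5})$ quantum queries.
\end{theorem}

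Thus coherent sampling is superpolynomially harder than classical sampling. In particular, a quantum sampler that works by preparing $\ket\pi$ and measuring it cannot match~\eqref{eq:classical} in its dependence on $d$. The same instances give a bound for integration.

\begin{theorem}[informal, see Theorem~\ref{thm:Z}]\label{thm:i2}
Estimating $Z$ within a factor of $2$ requires $\widetilde\Omega(d^{1/5})$ quantum queries.
\end{theorem}

Classically this task needs $d^{1-o(1)}$ queries~\cite{GLL}, and \cite{CLLWZ} ask whether quantum algorithms can be sublinear in $d$. Theorem~\ref{thm:i2} shows that they cannot be subpolynomial.

\paragraph{A lower bound for classical output.}
A quantum sampler need not prepare $\ket\pi$. Our third result covers all of them.

\begin{theorem}[informal, see Theorem~\ref{thm:sample}]\label{thm:i3}
Outputting a sample within constant total variation distance of $\pi$ requires $\exp(\Omega(\sqrt{\log d/\log\log d}))$ quantum queries.
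\end{theorem}

This is the lower bound in~\eqref{eq:classical}, now against quantum algorithms. Any quantum speedup must therefore fit inside the $\log\log d$ gap in the exponent.

\paragraph{A reduction to non-adaptive algorithms.}
The proofs rest on Theorems~\ref{thm:calculus} and~\ref{thm:reduction}. These play the role of the block Krylov reduction of~\cite{CDLLN}, for quantum algorithms and non-quadratic potentials. They allow us to fix all query points in advance, provided that the points may be complex. The price is a factor $\exp(\widetilde O(N^2))$ in the success probability of an $N$-query algorithm.

We note three limitations. We do not claim that the exponent $1/5$ is optimal. Theorem~\ref{thm:i1} concerns state preparation with the workspace returned to zero, the coherent model of~\cite{AT,AMRR}. Finally, our bounds are for finite precision, whereas~\eqref{eq:classical}, which we quote only for comparison, is stated for exact replies.

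\subsection{Related work}

\paragraph{Classical lower bounds.}
Zhou and Suzuki~\cite{ZS} introduced potentials built from layers of Gaussian fields, each hidden behind gates on the earlier layers, so that the cost doubles with each layer. Zou and Wang~\cite{ZW} sharpened the construction. The instance in Section~\ref{sec:gates} follows this design. Our kernels are different, since they must work at complex arguments, and our analysis does not use conditioning.

\paragraph{Quantum bounds for convex problems.}
Quantum lower bounds are known for non-smooth convex optimization~\cite{GKNS} and for matrix-vector queries~\cite{CHL}. Recent work treats high-accuracy convex optimization and real matrix-vector problems~\cite{Chi,Aug}. Minimizing a function of condition number $2$ is easy, so hardness of optimization cannot give our results. For quantum volume estimation see~\cite{Zha,CAG}, and for quantum sampling with local queries see~\cite{LWJ}.

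\paragraph{Tools.}
The norm in Section~\ref{sec:mult} is a Schur multiplier norm, closely related to the description of quantum algorithms by completely bounded forms~\cite{ABP}. Expanding holomorphic functions on a convex set in exponentials is a classical idea~\cite{Mar}. Lemma~\ref{lem:turan} is a vector-valued power sum inequality in the tradition of Tur\'an~\cite{Tur}. Its proof uses Blaschke products on Fock space, as in multivariable operator theory~\cite{Arv}.

\section{Technical overview}

\subsection{From adaptive queries to complex Gram matrices}

Our potentials are $|x|^2/2$ plus a function of a rotation-invariant Gaussian field on the sphere. An amplitude of a quantum algorithm is a sum over sequences $u_1,\dots,u_n$ of query directions. After we average over the field, each term is multiplied by a function $F$ of the Gram matrix $(\ip{u_j}{u_k})$. There are exponentially many terms in $d$, and they interfere, so it does not suffice to know that $F$ is small.

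We show that it does suffice for $F$ to be small at all Gram matrices of \emph{complex} unit vectors. These matrices form a convex set in $\binom n2$ complex variables. Its supporting half-spaces are given by positive semidefinite matrices. The exponential of each supporting functional is an amplitude of a unitary process on an auxiliary Fock space, so inserting it into the sum is harmless. The Cauchy--Leray formula writes $F$ as a superposition of these exponentials, with total weight $\exp(\widetilde O(n^2))\sup|F|$.

\subsection{Lower bounds via power sums}

For Theorems~\ref{thm:i1} and~\ref{thm:i2} the field $\Phi$ is spread over polynomial degrees up to about $M$. Smoothness allows variance about $d/M^3$ in each degree. A query $e^{i\theta\Phi}$ at the complex point $w$ leaves an imprint $\theta w^{\otimes m}$ on the coefficients of degree $m$. Coherence survives only if the imprints nearly cancel in every degree $m\ge1$.

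To detect a constant added to $\Phi$, the imprints must not cancel in degree $0$. A power sum inequality shows that these demands conflict when $n\le M$. For $M\approx n$ the amplitude is damped by $\exp(-d/n^3)$, up to logarithms in the exponent. This beats $\exp(\widetilde O(n^2))$ when $n\ll d^{1/5}$. For coherent sampling, the target amplitude $e^{-\Phi/2}$ acts as a query with imaginary $\theta$, which real queries cannot cancel in degree $0$.

\subsection{A lower bound via gated fields}

For Theorem~\ref{thm:i3} we use $k$ pairs of correlated fields $(A_i,B_i)$. The potential rewards large values of $A_i$, but only at points where $B_1,\dots,B_{i-1}$ are large. Under $\pi$, all $B_i$ are large.

Once the query points are fixed, the field values become operators with scalar commutators. A query to $A_i$ at one point can change $B_i$ at another only if the two operators fail to commute. We design the covariance so that this happens only at distances in a certain annulus, whose radius grows geometrically with $i$. Opening gate $i$ then requires two separated points at which the earlier gates are open. Hence $2^k$ points are needed.

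\section{Reduction to non-adaptive algorithms}\label{sec:reduction}

\subsection{Setup}\label{sec:setup}

Throughout, $d$ is sufficiently large and $c,C$ denote universal positive constants. Complex inner products are antilinear in the first argument. Let $\cV$ be the class of $C^2$ potentials with
\[
V(0)=0,\qquad\nabla V(0)=0,\qquad\tfrac23I\preceq\nabla^2V\preceq\tfrac43I.
\]
The precision is an integer $b$ with $\log_2d\le b\le d^{c_*}$, where $c_*>0$ is a small universal constant. Put $\G_b=2^{-b}\mathbb Z\cap[-2^b,2^b]$.

\begin{definition}[quantum first-order oracle]\label{def:oracle}
For $x,p\in\G_b^d$ and $t\in\G_b$, let
\[
O_V\ket{x,t,p}=\exp\bigl(itV(x)+i\ip p{\nabla V(x)}\bigr)\,\ket{x,t,p}.
\]
An $N$-query algorithm alternates $N$ calls to $O_V$ with arbitrary unitaries that do not depend on $V$, on a workspace of any finite size. A classical output is any randomized function of a final measurement.
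\end{definition}

This includes controlled and inverse queries. Appendix~\ref{app:oracle} shows that it also simulates oracles that return the digits of $V(x)$ and $\nabla V(x)$, and that we may take $p=0$. These simulations change $N$ and the precision of the queries by constant factors. So from now on all queries have $p=0$. Our lower bounds are proved for a random potential, so we may also fix any classical randomness.

Fix a smooth $\chi:\R\to[0,1]$ that is supported in $[1/4,4]$ and equals $1$ on $[1/2,2]$. For a function $\Psi$ on the unit sphere $\mathbb S^{d-1}$, define
\[
V_\Psi(x)=\tfrac12|x|^2+\chi(|x|/\sqrt d)\,\Psi(u),\qquad u=x/|x|.
\]
At $x=0$ we choose $u$ arbitrarily. Write $\Psi^{(s)}$ for the $s$-th derivative along a unit-speed great circle. By the chain rule, there is a universal $c_0>0$ such that
\begin{equation}\label{eq:admissible}
\max_{s=0,1,2}\sup|\Psi^{(s)}|\le c_0d\quad\Longrightarrow\quad V_\Psi\in\cV.
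\end{equation}
Up to a known phase, a query to $V_\Psi$ applies $e^{i\theta\Psi(u)}$ with $\theta=t\chi(|x|/\sqrt d)$. Here $\theta$ lies in a symmetric set $\Theta\subset[-2^b,2^b]$ with $|\Theta|\le2^{10b}$, because $|x|^2$ takes at most $d2^{4b}+1$ values.

We call $\{\sqrt d/2\le|x|\le2\sqrt d\}$ the \emph{shell}. Let $x,x'$ be independent with density proportional to $e^{-|x|^2/2}$, either on $\R^d$ or on $\G_b^d$. Their coordinates are independent, symmetric and sub-Gaussian, with variance $1+o(1)$. Hence both points lie in the shell except with probability $e^{-cd}$, and on that event
\begin{equation}\label{eq:overlap}
\Pr\{|\ip u{u'}|>s\}\le Ce^{-cds^2}\qquad\text{for all }s>0.
\end{equation}

\subsection{Path sums and multipliers}\label{sec:mult}

\begin{definition}[multiplier norm]
A \emph{path sum} is a linear functional on functions $f:(\mathbb S^{d-1})^n\to\C$ of the form
\[
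\Lambda(f)=\sum_{u_1,\dots,u_n}f(u_1,\dots,u_n)\,\ip{v'}{\Pi^n_{u_n}U_{n-1}\cdots U_1\Pi^1_{u_1}v}.
\]
Here $v,v'$ have norm at most $1$, the $U_j$ are contractions, and each $(\Pi^j_u)_u$ is a finite family of mutually orthogonal projections. Put $\|f\|_\star=\sup_\Lambda|\Lambda(f)|$.
\end{definition}

Split each query according to the values of $\theta$ and $u$. Then any matrix element of $n$ queries, interleaved with fixed contractions, equals
\begin{equation}\label{eq:expand}
\sum_{\theta\in\Theta^n}\Lambda_\theta\Bigl(\prod_{j=1}^ne^{i\theta_j\Psi(u_j)}\Bigr)
\end{equation}
for path sums $\Lambda_\theta$ that do not depend on $\Psi$. An acceptance probability of an $N$-query algorithm has this form with $n=2N$.

We recall the standard facts about bosonic Fock space~\cite[\S20]{Par}. To each vector $f$ of a complex Hilbert space there corresponds a self-adjoint operator $\X(f)$, real-linear in $f$. With $e_0$ denoting the vacuum,
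\begin{align}
\ip{e_0}{e^{i\X(f_n)}\cdots e^{i\X(f_1)}e_0}&=\exp\Bigl(-\frac12\sum_j\|f_j\|^2-\sum_{j<k}\ip{f_k}{f_j}\Bigr),\label{eq:weyl}\\
e^{i\tau\X(f)}\,\X(g)\,e^{-i\tau\X(f)}&=\X(g)-2\tau\im\ip fg\qquad(\tau\in\R).\label{eq:shift}
\end{align}
In particular, $\X(f)$ has law $\mathcal N(0,\|f\|^2)$ in the vacuum, and $\X(f)$ commutes with $\X(g)$ when $\ip fg$ is real.

Let $n\ge2$ and $m=\binom n2$. For $z=(z_{jk})_{j<k}\in\C^m$, let $H(z)$ be the Hermitian matrix with unit diagonal and entries $z_{jk}$ above it. Define
\[
\cE_\eta=\{z\in\C^m:H(z)\succeq-\eta I\}.
\]
Thus $\cE_0$ is the set of Gram matrices of complex unit vectors, and $\cE_\eta=(1+\eta)\cE_0$. We view a function of $z$ as a function on $(\mathbb S^{d-1})^n$ by setting $z_{jk}=\ip{u_j}{u_k}$.

\begin{lemma}[contractive exponentials]\label{lem:exp}
For a Hermitian matrix $S\succeq0$, let $\ell_S(z)=\frac12\sum_jS_{jj}+\sum_{j<k}S_{kj}z_{jk}$. Then $\|e^{-\ell_S}\|_\star\le1$.
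\end{lemma}

\begin{proof}
Write $S_{kj}=\ip{\alpha_k}{\alpha_j}$. By~\eqref{eq:weyl} with $f_j=\alpha_j\otimes u_j$, the number $\Lambda(e^{-\ell_S})$ is the matrix element between $v\otimes e_0$ and $v'\otimes e_0$ of a product of the operators $U_j\otimes I$ and $\sum_u\Pi^j_u\otimes e^{i\X(\alpha_j\otimes u)}$. All of these are contractions.
\end{proof}

\subsection{From real to complex Gram matrices}

\begin{theorem}[holomorphic multipliers]\label{thm:calculus}
Let $0<\eta<1$ and let $F$ be holomorphic in a neighborhood of $\cE_\eta$. Then, for every $d$,
\[
\|F\|_\star\le(n/\eta)^{Cn^2}\sup_{\cE_\eta}|F|.
\]
\end{theorem}

\begin{proof}
We use the Cauchy--Leray formula~\cite[Ch.~IV, \S3]{Ran}. Let $\mathcal D=\{\rho<\eta\}\subset\C^m$ be a bounded convex domain, where $\rho$ is smooth with non-vanishing gradient on $\partial\mathcal D$. If $F$ is holomorphic near $\overline{\mathcal D}$, then for $z\in\mathcal D$,
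\begin{equation}\label{eq:leray}
F(z)=\frac1{(2\pi i)^m}\int_{\partial\mathcal D}F(\zeta)\,
\frac{\partial\rho\wedge(\bar\partial\partial\rho)^{m-1}}{\bigl(\sum_{j<k}\frac{\partial\rho}{\partial\zeta_{jk}}(\zeta)\,(\zeta_{jk}-z_{jk})\bigr)^m}.
\end{equation}
We take
\[
\rho(\zeta)=\beta^{-1}\log\tr e^{-\beta H(\zeta)},\qquad\beta=\frac{2\log n}\eta.
\]
This function is smooth and convex, and $-\lambda_{\min}(H)\le\rho\le-\lambda_{\min}(H)+\eta/2$. Hence $\cE_0\subset\mathcal D$ and $\overline{\mathcal D}\subset\cE_\eta$. Convexity also shows that the gradient of $\rho$ does not vanish on $\partial\mathcal D$.

Fix $\zeta\in\partial\mathcal D$ and put $S=e^{-\beta H(\zeta)}/\tr e^{-\beta H(\zeta)}\succeq0$. Then $\partial\rho/\partial\zeta_{jk}=-S_{kj}$, so the denominator in~\eqref{eq:leray} is $(\ell_S(z)-\ell_S(\zeta))^m$. Since the entropy of $S$ is at most $\log n$,
\[
-2\re\ell_S(\zeta)=-\tr(SH(\zeta))=\rho(\zeta)+\beta^{-1}\tr(S\log S)\ge\eta/2.
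\]
Also $\re\ell_S\ge0$ on $\cE_0$. For $z\in\cE_0$ we may therefore write
\[
\frac1{(\ell_S(z)-\ell_S(\zeta))^m}=\frac1{(m-1)!}\int_0^\infty\lambda^{m-1}e^{\lambda\ell_S(\zeta)}\,e^{-\ell_{\lambda S}(z)}\,d\lambda.
\]
By Lemma~\ref{lem:exp}, this function of $z$ has multiplier norm at most $(4/\eta)^m$.

It remains to bound the total variation of $\partial\rho\wedge(\bar\partial\partial\rho)^{m-1}$ on $\partial\mathcal D$. The first derivatives of $\rho$ are $O(1)$ and its second derivatives are $O(\beta)$. The domain is convex and lies in a ball of radius $2\sqrt m$, so its surface area is at most $C^m$. The total variation is thus at most $(Cm\beta)^{Cm}$. Applying a path sum to~\eqref{eq:leray} gives the theorem.
\end{proof}

\subsection{Reduction to Gaussian schemes}

For nonlinear functions of a field we need to interpret $F$ at complex arguments. Let $Y$ be a centered $\R^r$-valued Gaussian field on $\mathbb S^{d-1}$ with
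\[
\E[Y(u)Y(u')^\top]=\cK(\ip u{u'}),\qquad\cK(z)=\sum_{l=0}^DC_lz^l.
\]
Here the $C_l$ are real positive semidefinite matrices, $D\ge1$, and $\|\cK(1)\|\le D$.

\begin{definition}[Gaussian scheme]
A \emph{$\sigma$-scheme} consists of unit vectors $w_1,\dots,w_n\in\C^n$ and Hilbert space vectors $f_{j,\alpha}$, for $j\le n$ and $\alpha\le r$, such that every $\ip{f_{j,\alpha}}{f_{j,\alpha'}}$ is real and
\[
\bigl|\ip{f_{k,\alpha}}{f_{j,\alpha'}}-\cK(\ip{w_k}{w_j})_{\alpha\alpha'}\bigr|\le2\sigma^2\qquad\text{for all }j,k,\alpha,\alpha'.
\]
We write $\Y_j$ for the commuting tuple $(\X(f_{j,\alpha}))_{\alpha\le r}$.
\end{definition}

One should think of $\Y_j$ as the value of $Y$ at the complex point $w_j$. These points are deterministic.

\begin{theorem}[reduction to Gaussian schemes]\label{thm:reduction}
Let $0<\sigma<1$, let $h_1,\dots,h_n:\R^r\to\C$ be bounded and continuous, and let $\xi_1,\dots,\xi_n\sim\mathcal N(0,I_r)$ be independent of each other and of $Y$. Then
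\[
\Bigl\|\,\E\prod_{j=1}^nh_j\bigl(Y(u_j)+\sigma\xi_j\bigr)\Bigr\|_\star
\le\Bigl(\frac{nrD}\sigma\Bigr)^{Cn^2}\sup_{\sigma\text{-schemes}}\bigl|\ip{e_0}{h_n(\Y_n)\cdots h_1(\Y_1)\,e_0}\bigr|.
\]
\end{theorem}

\begin{proof}
Consider $nr\times nr$ matrices with diagonal blocks $\cK(1)+\sigma^2I$ and with $(k,j)$ block $\cK(z_{jk})$ for $j<k$. Let $\Gamma(z)$ be the symmetric such matrix and $\Gamma_{\rm H}(z)$ the Hermitian one. They have the same real part. For $z\in\cE_0$, the Schur product theorem gives $\Gamma_{\rm H}(z)\succeq\sigma^2I$.

Put $\eta=\sigma^2/(6nrD^2)$. For $z\in\cE_\eta$ let $z'=z/(1+\eta)\in\cE_0$. On the disk of radius $1+\eta$ we have $\|\cK'\|\le3D^2$ entrywise. Hence the entries of $\Gamma_{\rm H}(z)$ and $\Gamma_{\rm H}(z')$ differ by at most $\sigma^2/(2nr)$, and $\Gamma_{\rm H}(z)\succeq\sigma^2I/2$.

In particular $\re\Gamma(z)\succ0$. So $s\mapsto\exp(-s^\top\Gamma(z)s/2)$ is the Fourier transform of an integrable function $p_z$, which depends holomorphically on $z$ near $\cE_\eta$. Define
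\[
F(z)=\int\prod_jh_j(y_j)\,p_z(y)\,dy.
\]
This is holomorphic near $\cE_\eta$, and at real Gram matrices it is the expectation in the statement.

Given $z\in\cE_\eta$, choose $f_{j,\alpha}$ with Gram matrix $\Gamma_{\rm H}(z)$, and unit vectors $w_j$ with $\ip{w_k}{w_j}=z'_{jk}$ for $j<k$. These form a $\sigma$-scheme. We claim that
\[
F(z)=\ip{e_0}{h_n(\Y_n)\cdots h_1(\Y_1)\,e_0}.
\]
For $h_j(y)=e^{i\ip{s_j}y}$ this is~\eqref{eq:weyl}. Both sides are multilinear in the $h_j$ and continuous under bounded pointwise convergence. Every bounded continuous function is such a limit of trigonometric polynomials, so the claim follows. Now apply Theorem~\ref{thm:calculus}.
\end{proof}

\section{Polynomial lower bounds via power sums}\label{sec:poly}

Let $\ket{\pi_V}$ be the unit vector proportional to $\sum_{x\in\G_b^d}e^{-V(x)/2}\ket x$. We prove the following two theorems.

\begin{theorem}[lower bound for coherent sampling]\label{thm:coherent}
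Suppose that for every $V\in\cV$, the final state of an $N$-query algorithm has inner product of modulus at least $1/10$ with $\ket{\pi_V}\ket0$. Then $N\ge c\,d^{1/5}/(b\log d)^{1/3}$.
\end{theorem}

\begin{theorem}[lower bound for normalizing constants]\label{thm:Z}
Suppose that for every $V\in\cV$, an $N$-query algorithm estimates $\int e^{-V}$ within a factor of $2$ with probability at least $2/3$. Then $N\ge c\,d^{1/5}/(b\log d)^{1/3}$.
\end{theorem}

\subsection{Construction of the potentials}

For a small constant $c_1>0$, set
\[
M=\lceil d^{1/5}\rceil,\qquad\varrho=1-\frac1M,\qquad\nu=\frac{c_1d}{M^3\log d},\qquad K(z)=\nu\sum_{l\ge1}\varrho^lz^l.
\]
Let $\Phi$ be the centered Gaussian field on the sphere with covariance $K(\ip u{u'})$. We have $K(1+\frac1{2M})\le2\nu M$. By Lemma~\ref{lem:sup} with $D=2M$, with probability $1-e^{-d}$,
\begin{equation}\label{eq:Phi}
\sup|\Phi^{(s)}|\le C\sqrt{c_1}\,d\,M^{(s-2)/2}\qquad(s=0,1,2).
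\end{equation}
On this event $V_{\Phi+a}\in\cV$ for every constant $a\in[0,2]$, by~\eqref{eq:admissible}.

Let $z=\ip u{u'}$ be as in~\eqref{eq:overlap}. For $|z|\le1/2$ we have $|K(z)|\le2\nu|z|$, where $\nu=o(\sqrt d)$. For all $|z|\le1$ we have $|K(z)|\le\nu M=o(d)$. Therefore
\begin{equation}\label{eq:second}
\E e^{K(z)}\to1,\qquad\E\bigl(e^{K(z)/2}-1\bigr)^2\to0.
\end{equation}
The average of $e^{-\Phi(u)-K(1)/2}$ over the shell, under either Gaussian weight, has mean $1$ and second moment $\E e^{K(z)}$. So it tends to $1$ in probability. By~\eqref{eq:Phi}, the complement of the shell contributes at most $e^{-cd+Cd/M}$ to any of our Gaussian averages. In particular, for $a\in[0,2]$,
\begin{equation}\label{eq:Zconc}
\frac1{\overline Z}\int e^{-V_{\Phi+a}}\to e^{-a}\quad\text{in probability},\qquad\overline Z=(2\pi)^{d/2}e^{K(1)/2}.
\end{equation}

\subsection{A power sum inequality}

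\begin{lemma}[power sums of vectors]\label{lem:turan}
For complex unit vectors $w_1,\dots,w_n$, numbers $\tau_j\in\C$, and $0<\varrho<1$,
\[
\sum_{l\ge1}\varrho^l\,\Bigl\|\sum_j\tau_jw_j^{\otimes l}\Bigr\|^2\ge\frac{\varrho^n}{1-\varrho^n}\,\Bigl|\sum_j\tau_j\Bigr|^2.
\]
\end{lemma}

\begin{proof}
Let $s=\sqrt\varrho$. Work in the direct sum of all tensor powers, and let $e$ be the unit vector of degree $0$. Put $k_j=\bigoplus_{l\ge0}s^lw_j^{\otimes l}$. Then $f=\sum_j\tau_jk_j=Te+f'$, where $T=\sum_j\tau_j$ and $f'\perp e$. The left side of the inequality is $\|f'\|^2$.

Define a contraction $L_j$ by $L_je=0$ and $L_j(v_1\otimes\cdots\otimes v_l)=\ip{w_j}{v_1}\,v_2\otimes\cdots\otimes v_l$. The operator $B_j=(s-L_j)(1-sL_j)^{-1}$ is also a contraction, because
\[
\|(1-sL_j)v\|^2-\|(s-L_j)v\|^2=(1-s^2)\bigl(\|v\|^2-\|L_jv\|^2\bigr)\ge0.
\]
We have $L_jk_{j'}=s\ip{w_j}{w_{j'}}k_{j'}$. So each $k_{j'}$ is an eigenvector of each $B_j$, and $B_jk_j=0$. Also $B_je=se$. The product $B=B_1\cdots B_n$ thus satisfies $Bf=0$ and $Be=s^ne$, which gives
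\[
0=\ip e{Bf}=s^nT+\ip{B^*e}{f'}.
\]
The component of $B^*e$ orthogonal to $e$ has squared norm at most $1-s^{2n}$. Apply Cauchy--Schwarz.
\end{proof}

\begin{proposition}[damping]\label{prop:damping}
Let $2\le n\le M$ and $\tau\in\C^n$ with $|\tau_j|\le2^b$. Define
\[
F_\tau(z)=\exp\Bigl(-\frac{K(1)}2\sum_j|\tau_j|^2-\sum_{j<k}\bar\tau_j\tau_kK(z_{jk})\Bigr).
\]
Then $\|F_\tau\|_\star\le\exp\bigl(Cn^2b-\frac{\nu M}{8n}\,|\sum_j\tau_j|^2\bigr)$.
\end{proposition}

\begin{proof}
For $z\in\cE_0$, write $z_{jk}=\ip{w_j}{w_k}$. Then
\[
-2\log|F_\tau(z)|=\nu\sum_{l\ge1}\varrho^l\,\Bigl\|\sum_j\tau_jw_j^{\otimes l}\Bigr\|^2\ge\frac{\nu M}{4n}\,\Bigl|\sum_j\tau_j\Bigr|^2,
\]
by Lemma~\ref{lem:turan} and the bounds $\varrho^n\ge1/4$ and $1-\varrho^n\le n/M$. Take $\eta=2^{-6b}$. On the disk of radius $1+\frac1{2M}$ we have $|K'|\le4\nu M^2$. So replacing $z$ by $(1+\eta)z$ changes the exponent by at most $4n^24^b\nu M^2\eta\le1$. Apply Theorem~\ref{thm:calculus}.
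\end{proof}

Suppose that $N<c\,d^{1/5}/(b\log d)^{1/3}$ with $c$ small enough, and that $2\le n\le2N+2$. Then $n\le M$, and $n^3b$ is at most a small multiple of $\nu M\asymp d^{3/5}/\log d$. Hence
\begin{equation}\label{eq:small}
|\Theta|^n\,\|F_\tau\|_\star=o(1)\qquad\text{uniformly over $\tau$ with }\Bigl|\sum_j\tau_j\Bigr|\ge\frac1{10}.
\end{equation}
We assume this bound on $N$ in the next two proofs and derive contradictions.

\subsection{Proofs of the lower bounds}

\begin{proof}[Proof of Theorem~\ref{thm:Z}]
We may assume $N\ge1$. For $a\in\R$, let $p(a)$ be the probability that the estimate exceeds $\overline Z/e$ when the algorithm runs on $V_{\Phi+a}$, averaged over $\Phi$. By~\eqref{eq:Zconc}, $p(0)-p(2)\ge1/3-o(1)$.

Take expectations in~\eqref{eq:expand} with $n=2N$. This gives
\[
p(a)=\sum_{\theta\in\Theta^n}e^{ia\sum_j\theta_j}\,\Lambda_\theta(F_\theta).
\]
By~\eqref{eq:small}, the terms with $|\sum_j\theta_j|\ge1/10$ contribute $o(1)$, uniformly in $a$. The remaining terms form an exponential sum $\tilde p(a)$ with frequencies in $[-1/10,1/10]$. Since $p$ is a probability for every real $a$, we have $|\tilde p|\le1+o(1)$ on $\R$. Bernstein's inequality gives $|\tilde p'|\le1/10+o(1)$. Hence $p(0)-p(2)\le1/5+o(1)$, a contradiction.
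\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coherent}]
Let $\gamma$ be the probability distribution on $\G_b^d$ proportional to $e^{-|x|^2/2}$. Define
\[
\phi(x)=\sqrt{\gamma(x)}\,e^{-\Phi(u)/2-K(1)/4}
\]
on the shell, and $\phi(x)=0$ elsewhere. By the discussion following~\eqref{eq:second}, the distance between $\phi$ and $\ket{\pi_{V_\Phi}}$ tends to $0$ in probability. Let $\psi(x)$ be the amplitude of $\ket x\ket0$ in the final state on input $V_\Phi$. It suffices to show that
\[
\E|\ip\phi\psi|^2=\E\sum_{x,x'}\phi(x)\phi(x')\,\psi(x)\overline{\psi(x')}\to0.
\]

First we multiply each summand by $e^{-K(\ip u{u'})/2}$. On the shell, $\E[\phi(x)^2\phi(x')^2]=\gamma(x)\gamma(x')e^{K(\ip u{u'})}$. Since $\|\psi\|\le1$, Cauchy--Schwarz shows that this changes the expectation by at most
\[
\Bigl(\sum_{x,x'\text{ in the shell}}\gamma(x)\gamma(x')\bigl(e^{K(\ip u{u'})/2}-1\bigr)^2\Bigr)^{1/2},
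\]
which is $o(1)$ by~\eqref{eq:second}.

Next, $\overline\psi$ is itself produced by an $N$-query algorithm: conjugate all unitaries and negate $t$. So $\psi(x)\overline{\psi(x')}$ is an amplitude of a $2N$-query algorithm with two output registers. Treat $u$ and $u'$ as two more points $u_{n-1},u_n$ of a path sum, with $n=2N+2$. The final vector $v'$ is $\sqrt\gamma\otimes\sqrt\gamma$, restricted to the shell, with the workspace equal to zero. The modified expectation is then a sum over $\theta\in\Theta^{2N}$ of path sums applied to
\[
e^{-K(1)/2-K(z_{n-1,n})/2}\;\E\exp\Bigl(i\sum_{j\le2N}\theta_j\Phi(u_j)-\frac{\Phi(u_{n-1})+\Phi(u_n)}2\Bigr).
\]
The last two points contribute $K(1)/4+K(z_{n-1,n})/4$ to the logarithm of the expectation, and their cross terms with $u_j$ are $-\frac i2\theta_j(K(z_{j,n-1})+K(z_{jn}))$. The displayed function is therefore exactly $F_\tau$ with
\[
\tau=(\theta_1,\dots,\theta_{2N},\,i/2,\,i/2).
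\]
The $\theta_j$ are real, so $|\sum_j\tau_j|\ge1$. By~\eqref{eq:small} the modified expectation is $o(1)$.
\end{proof}

\section{A lower bound for classical samples via gated fields}\label{sec:gates}

\begin{theorem}[lower bound for sampling]\label{thm:sample}
Suppose that for every $V\in\cV$, the output of an $N$-query quantum algorithm is within total variation distance $9/10$ of $\pi\propto e^{-V}$. Then $N\ge\exp(c\sqrt{\log d/\log b})$.
\end{theorem}

We construct a random potential and a test function. Proposition~\ref{prop:target} shows that the target passes the test. Proposition~\ref{prop:scheme} shows that short Gaussian schemes fail it.

\subsection{Construction of the potentials}

\begin{lemma}[two kernels]\label{lem:kernels}
Let $M\ge1$ and $L\ge C$ be integers, and put $\epsilon=8L2^{-L}$. There are real polynomials $\mathsf a(z)=\sum_{l\ge1}\mathsf a_lz^l$ and $\mathsf c(z)=\sum_{l\ge1}\mathsf c_lz^l$ of degree at most $4ML^3$, with $|\mathsf c_l|\le\mathsf a_l$ and $\mathsf a(1)\le8L$, such that for complex $|z|\le1$:
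\begin{enumerate}
\item if $|1-z|\le1/(4ML^2)$, then $|\mathsf c(z)-1|\le\epsilon$;
\item if $|1-z|\ge4/M$, then $|\mathsf a(z)|\le\epsilon$ and $|\mathsf c(z)|\le\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s=1-1/L$ and $B(w)=\bigl(\frac{1-w}{1-sw}\bigr)^L$. On the disk $|w|\le1+\frac1{2L}$ we have $|1-w|\le|s^{-1}-w|$, so $|B|\le s^{-L}\le4$. By Cauchy's estimates, $1-B(w)=\sum_{l\ge1}\beta_lw^l$ with $|\beta_l|\le4(1+\frac1{2L})^{-l}$. Thus $\sum_l|\beta_l|\le8L$ and $\sum_{l>4L^2}|\beta_l|\le2^{-L}$. Put
\[
q(z)=\Bigl(\frac1M\sum_{l=1}^Mz^l\Bigr)^L,\qquad\mathsf c=\sum_{l=1}^{4L^2}\beta_l\,q^l,\qquad\mathsf a=\sum_{l=1}^{4L^2}|\beta_l|\,q^l.
\]
The polynomial $q$ has non-negative coefficients and $q(1)=1$, which gives the claims about coefficients.

In the first case, $|1-q|\le ML|1-z|\le1/(4L)$. Then $|1-sq|\ge3/(4L)$, so $|B(q)|\le2^{-L}$ and $|\mathsf c-1|\le2\cdot2^{-L}$. In the second case, $|q|\le(2/(M|1-z|))^L\le2^{-L}$.
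\end{proof}

For a small constant $c_2>0$, set
\begin{gather*}
L=10b,\qquad k=\bigl\lfloor c_2\sqrt{\log d/\log b}\,\bigr\rfloor,\qquad M_i=L^{3(k-i)},\\
D=4L^{3k},\qquad P=D^3,\qquad\lambda_i=d^{1/8}P^{1-i}.
\end{gather*}
We choose $c_2$ so that $P^k\le d^{1/100}$, and then $c_*$ so that $k\ge4$. In particular $L,D,P,2^k\le d^{1/100}$ and $\lambda_k\ge d^{1/10}$.

Let $\mathsf a^i,\mathsf c^i$ be given by Lemma~\ref{lem:kernels} with $M=M_i$. Let $Y=(A_1,B_1,\dots,A_k,B_k)$ be the Gaussian field whose covariance $\cK$ is block diagonal, with blocks
\[
\begin{pmatrix}\mathsf a^i&\mathsf c^i\\\mathsf c^i&\mathsf a^i\end{pmatrix}.
\]
The coefficients of $\cK$ are positive semidefinite, and $\|\cK(z)\|\le16L|z|$ for $|z|\le1$.

Fix a smooth compactly supported $\varphi$ with $\varphi(y)=y$ on $[-1,1]$. Fix a smooth $\omega:\R\to[0,1]$ that vanishes on $(-\infty,1/4]$ and equals $1$ on $[1/2,\infty)$. Define functions on $\R^{2k}$ by
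\[
W_i=-\sum_{j=1}^iP\lambda_j^2\,\varphi\Bigl(\frac{A_j}{P\lambda_j}\Bigr)\prod_{l<j}\omega\Bigl(\frac{B_l}{\lambda_l}\Bigr),\qquad W=W_k,\qquad G=\prod_{l=1}^k\omega\Bigl(\frac{B_l}{\lambda_l}\Bigr).
\]
The potential is $V=V_{W\circ Y}$, and the test function is $x\mapsto G(Y(u))$. Note that $W_i$ depends only on $A_1,\dots,A_i$ and $B_1,\dots,B_{i-1}$, and that
\begin{equation}\label{eq:closed}
B_i\le\lambda_i/4\quad\Longrightarrow\quad W=W_i\ \text{ and }\ G=0.
\end{equation}

\begin{proposition}[the target passes the test]\label{prop:target}
With probability $1-o(1)$ we have $V\in\cV$. Moreover, $\int G(Y(u))\,\pi(dx)\to1$ in probability.
\end{proposition}

\begin{proof}
Since $\lambda_{i+1}=\lambda_i/P$, every second partial derivative of $W$ is $O(1/P)$. Thus
\[
|W|\le CP\lambda_1^2,\qquad|\nabla W|\le C\lambda_1,\qquad\|\nabla^2W\|\le Ck/P.
\]
By Lemma~\ref{lem:sup}, with high probability $|Y^{(s)}|^2\le CkLD^sd\log d$ for $s=0,1,2$. Hence
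\[
|(W\circ Y)^{(2)}|\le\frac{Ck^2LD\log d}P\,d+C\lambda_1D\sqrt{kLd\log d}=o(d),
\]
using $k,\log d\le L$ and $D\ge L^3$. The lower derivatives are $o(d)$ as well, so~\eqref{eq:admissible} applies.

Since $|W|=o(d)$, the shell has $\pi$-mass $1-o(1)$. On the shell, the direction $u$ has density $e^{-W(Y(u))}/Z_Y$ with respect to the uniform distribution.

We first show that $Z_Y$ concentrates. Fix $u,u'$ with overlap $z$, and scale the cross-covariance $\cK(z)$ of $Y(u)$ and $Y(u')$ by a factor $s\in[0,1]$. By Gaussian integration by parts, the derivative in $s$ of $\log\E e^{-W(Y(u))-W(Y(u'))}$ is at most $\|\cK(z)\|\sup|\nabla W|^2\le CLd^{1/4}|z|$. By~\eqref{eq:overlap},
\[
\E Z_Y^2/(\E Z_Y)^2\le\E e^{CLd^{1/4}|z|}\to1.
\]
So $Z_Y/\E Z_Y\to1$ in probability.

It now suffices to show that $G=1$ with probability $1-o(1)$ under the law on $\R^{2k}$ obtained by tilting $\mathcal N(0,\Sigma)$ by $e^{-W}$, where $\Sigma=\cK(1)$. Write $y=\Sigma^{1/2}g$. The potential $|g|^2/2+W(\Sigma^{1/2}g)$ is $\frac12$-strongly convex, because $Lk/P=o(1)$. Let $\lambda=(\lambda_1,0,\dots,\lambda_k,0)$. At $y_*=\Sigma\lambda$ we have
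\[
A_i=\mathsf a^i(1)\lambda_i<P\lambda_i,\qquad B_i=\mathsf c^i(1)\lambda_i\ge0.9\lambda_i.
\]
Therefore $\nabla W(y_*)=-\lambda$, and $g_*=\Sigma^{1/2}\lambda$ is the minimizer. Strong convexity gives $\E|g-g_*|^2\le4k$, so $\E|y-y_*|^2\le64kL=o(\lambda_k^2)$. By Markov's inequality, $B_i\ge\lambda_i/2$ for all $i$ with probability $1-o(1)$.
\end{proof}

\subsection{Lower bound against Gaussian schemes}

Put $\sigma=2^{-3b}$, so that $\epsilon\le\sigma^2$. For a function $g$ on $\R^{2k}$ with $|g|\le1$, let $g^\sigma$ be its convolution with $\mathcal N(0,\sigma^2I)$. This extends to an entire function, and
\begin{equation}\label{eq:entire}
|g^\sigma(y+iy')|\le\exp\bigl(|y'|^2/(2\sigma^2)\bigr)\qquad(y,y'\in\R^{2k}).
\end{equation}

\begin{proposition}[schemes fail the test]\label{prop:scheme}
Let $N+1<2^k$. Put $h_j=(e^{i\theta_jW})^\sigma$ for $j\le N$, with $\theta_j\in\R$, and put $h_{N+1}=G^\sigma$. Then every $\sigma$-scheme satisfies
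\[
\|h_{N+1}(\Y_{N+1})\cdots h_1(\Y_1)\,e_0\|\le4(N+1)\exp\bigl(-\lambda_k^2/(CL)\bigr).
\]
\end{proposition}

We first record which gates could be open at which points. Fix a scheme and let
\[
\Delta(j,l)=|1-\ip{w_j}{w_l}|^{1/2}.
\]
This satisfies the triangle inequality~\cite[Proposition~5.1.2]{Rud}. Put
\[
r_i=\frac1{2L\sqrt{M_i}},\qquad R_i=\frac2{\sqrt{M_i}}\qquad(0\le i\le k).
\]
The two cases of Lemma~\ref{lem:kernels} at level $i$ are $\Delta\le r_i$ and $\Delta\ge R_i$. For large $d$ we have $6R_{i-1}\le r_i/2$.

Define nested sets $S_0=\{1,\dots,N+1\}\supset S_1\supset\cdots\supset S_k$ recursively. An index $j\in S_{i-1}$ belongs to $S_i$ if it has a \emph{witness}: an index $l<j$ with $\Delta(j,l)<R_i$ such that either
\[
l\in S_i,\qquad\text{or}\qquad l\in S_{i-1}\ \text{ and }\ \Delta(j,l)>r_i.
\]

\begin{lemma}[doubling]\label{lem:doubling}
If $j\in S_i$, then at least $2^i$ indices lie within distance $3R_i$ of $j$.
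\end{lemma}

\begin{proof}
We induct on $i$, the case $i=0$ being trivial. Let $j'$ be the smallest element of $S_i$ with $\Delta(j,j')\le r_i/2$, and let $l<j'$ be its witness. Then $l\in S_{i-1}$ and $\Delta(j,l)\le2R_i$. If $\Delta(j,l)\le r_i/2$, then $\Delta(j',l)\le r_i$. This forces $l\in S_i$, contradicting the choice of $j'$. So $\Delta(j,l)>r_i/2$.

The balls of radius $3R_{i-1}$ around $j$ and $l$ are therefore disjoint. Each contains $2^{i-1}$ indices, and both lie within distance $3R_i$ of $j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:scheme}]
By Lemma~\ref{lem:doubling}, $S_k$ is empty. Let $i(j)$ be the index with $j\in S_{i(j)-1}\setminus S_{i(j)}$. Define the truncated queries
\[
\tilde h_j=(e^{i\theta_jW_{i(j)}})^\sigma\quad(j\le N),\qquad\tilde h_{N+1}=0,
\]
and let $\psi_j=\tilde h_j(\Y_j)\cdots\tilde h_1(\Y_1)e_0$, with $\psi_0=e_0$. All these operators are contractions and $\psi_{N+1}=0$. By telescoping, the norm in the statement is at most
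\[
\sum_{j=1}^{N+1}\bigl\|(h_j-\tilde h_j)(\Y_j)\,\psi_{j-1}\bigr\|.
\]
Fix $j$, write $i=i(j)$, and let $\mathsf B=\X(f)$ be the $B_i$-component of $\Y_j$. By~\eqref{eq:closed}, $|h_j-\tilde h_j|\le2e^{-\lambda_i^2/128}$ wherever $B_i\le\lambda_i/8$. So the $j$-th term is at most
\begin{equation}\label{eq:term}
2e^{-\lambda_i^2/128}+2\,\bigl\|\mathbf 1\{\mathsf B>\lambda_i/8\}\,\psi_{j-1}\bigr\|.
\end{equation}

We claim that if $l<j$ and $\tilde h_l$ depends on the coordinate $\alpha$, then $|\im\ip f{f_{l,\alpha}}|\le3\sigma^2$. By the definition of a scheme, it is enough that the corresponding entry of $\cK(\ip{w_j}{w_l})$ have imaginary part at most $\epsilon$ in modulus. There are three cases. In the last two we use that $j$ has no witness at level $i$.
\begin{itemize}
\item If $\alpha$ is neither $A_i$ nor $B_i$, the entry is zero.
\item If $\alpha=A_i$, then $i\le i(l)$, so $l\in S_{i-1}$. Hence $\Delta(j,l)\le r_i$ or $\Delta(j,l)\ge R_i$. The entry $\mathsf c^i$ is then within $\epsilon$ of $1$ or of $0$.
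\item If $\alpha=B_i$, then $i<i(l)$, so $l\in S_i$. Hence $\Delta(j,l)\ge R_i$, and $|\mathsf a^i|\le\epsilon$.
\end{itemize}
By the claim and~\eqref{eq:shift}, there are real vectors $\kappa_l$ with $|\kappa_l|^2\le72k\sigma^4$ such that, for real $\tau$,
\[
e^{\sqrt{-1}\,\tau\mathsf B}\psi_{j-1}=\tilde h_{j-1}(\Y_{j-1}+\tau\kappa_{j-1})\cdots\tilde h_1(\Y_1+\tau\kappa_1)\,e^{\sqrt{-1}\,\tau\mathsf B}e_0.
\]
The right side extends to an entire vector-valued function of $\tau$. By the spectral theorem, $\psi_{j-1}$ lies in the domain of $e^{s\mathsf B}$ for all real $s$, and the identity holds for imaginary $\tau$. Using~\eqref{eq:entire} and $\|f\|^2\le8L+1$, we obtain
\[
\|e^{s\mathsf B}\psi_{j-1}\|\le\exp\bigl(s^2(36Nk\sigma^2+\|f\|^2)\bigr)\le e^{10Ls^2}.
\]
Optimizing over $s$ gives $\|\mathbf 1\{\mathsf B>y\}\psi_{j-1}\|\le e^{-y^2/(40L)}$ for $y>0$. Insert this into~\eqref{eq:term} and sum over $j$.
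\end{proof}

\subsection{From Gaussian schemes to query algorithms}

\begin{proof}[Proof of Theorem~\ref{thm:sample}]
Suppose that $N+1<2^k$, and put $n=2N+1\ge3$. With the classical randomness fixed, the direction $u$ of the output is a function of the final measurement. As in~\eqref{eq:expand}, the expected value of $G(Y(u))$ for a fixed $Y$ is
\[
\sum_{\theta\in\Theta^{2N}}\Lambda_\theta\Bigl(\prod_{j=1}^ng_j(Y(u_j))\Bigr),
\]
where $g_{N+1}=G$ and $g_j=e^{i\theta_jW}$ for $j\ne N+1$.

Replace each $g_j(Y(u_j))$ by $g_j^\sigma(Y(u_j)+\sigma\xi_j)$, with $\xi_j$ as in Theorem~\ref{thm:reduction}. Each $g_j$ is $C2^b\lambda_1$-Lipschitz. So each of the $n$ contractions in the original matrix element changes by at most $C2^b\lambda_1\sigma(|\xi_j|+\sqrt{2k})$ in operator norm. The total change has expectation $o(1)$.

Now average over $Y$ and the $\xi_j$, and apply Theorem~\ref{thm:reduction}. In each scheme the factors after the $(N+1)$-st are contractions, so Proposition~\ref{prop:scheme} applies. The expected value of the test is at most
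\[
o(1)+\exp\bigl(Cn^2b-\lambda_k^2/(CL)\bigr)=o(1),
\]
because $n^2b\le d^{1/20}$ and $\lambda_k^2/L\ge d^{0.19}$.

By Proposition~\ref{prop:target}, the test has expected value $1-o(1)$ under the target, and $V\in\cV$ with probability $1-o(1)$. So for some $V\in\cV$ the total variation distance is $1-o(1)$. This contradiction shows that $N\ge2^k-1$, which proves the theorem.
\end{proof}

\appendix

\section{Other oracle models}\label{app:oracle}

A \emph{digital oracle} for $V$ maps $\ket{x,y}$ to $\ket{x,y\oplus\tilde v(x)}$ for $x\in\G_b^d$. Here $\tilde v(x)$ is a fixed-point vector within $2^{-b}$, in each coordinate, of $v(x)=(V(x),\nabla V(x))$. An algorithm in this model must succeed for every such $\tilde v$. The following simulation is standard, and uses the ideas of~\cite{Jor,BBBV}.

\begin{lemma}[value queries suffice]
Let $V\in\cV$ and $N\le d$. An algorithm that makes $N$ queries to $O_V$, or to a digital oracle, can be simulated with $O(N)$ queries that have $p=0$ and precision $O(b)$. The simulation may use classical randomness, and the expected error in the final state is $o(1)$.
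\end{lemma}

\begin{proof}
Let $\tau=2^{5b}$. The phase $(t-\tau)V(x)+\tau V(x+p/\tau)$ can be applied with two value queries of precision $6b$. It differs from $tV(x)+\ip p{\nabla V(x)}$ by at most $|p|^2/\tau\le d^{-2}$. This handles $O_V$.

For digital oracles, draw independent uniform vectors $a(x)\in[0,2^{-b})^{d+1}$. Let $\tilde v_a(x)$ be $v(x)+a(x)$ rounded down to multiples of $2^{-b}$. The phase applied by $O_V$ is linear in $(t,p)$. So one query of precision $O(b)$ runs phase estimation on all coordinates of $v(x)$ at once, with accuracy $2^{-10b}$ and total failure probability $2^{-6b}$. We add $a(x)$, round, write the answer, and undo the estimation.

This implements $\tilde v_a$ with error $O(2^{-3b})$ unless a coordinate of $v(x)+a(x)$ is within $2^{-10b}$ of a rounding boundary. Call such $x$ exceptional. Each $x$ is exceptional independently, with probability at most $2^{-7b}$. Obtain $a'$ from $a$ by resampling $a(x)$ at each exceptional $x$ until it is no longer exceptional. Then $\tilde v_{a'}$ is a valid digital oracle, and it is independent of the exceptional set. So at each query, the run with $\tilde v_{a'}$ puts expected weight at most $2^{-7b}$ on exceptional points. By the hybrid argument, its final state is within expected distance $O(N2^{-3b})$ of the simulation.
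\end{proof}

\section{Uniform bounds for Gaussian fields}

\begin{lemma}[derivatives on the sphere]\label{lem:sup}
Let $\Phi$ be a centered Gaussian field on $\mathbb S^{d-1}$ with covariance $K(\ip u{u'})$, where $K$ is a power series with non-negative coefficients. Suppose that $K(1+1/D)\le v$ for an integer $1\le D\le d$. Then with probability at least $1-e^{-d}$,
\[
\sup|\Phi^{(s)}|\le C\sqrt{vD^sd\log d}\qquad(s=0,1,2).
\]
\end{lemma}

\begin{proof}
First suppose that $K$ is a polynomial of degree at most $D'$, with $K(1)\le v'$. Then $\Phi$ is a polynomial of degree at most $D'$. For an orthonormal pair $(u,u')$, let $X(u,u')$ be the $s$-th derivative of $\Phi(u\cos\alpha+u'\sin\alpha)$ at $\alpha=0$. Differentiating $K(\cos\alpha)$ shows that $X(u,u')$ has variance at most $3v'D'^s$.

If the pair is rotated in any $2$-plane, $X$ is a trigonometric polynomial of degree at most $D'$ in the angle. Two pairs at distance $\delta$ are related by two such rotations with angles $O(\delta)$. By Bernstein's inequality, $\sup|X|$ is thus at most twice the maximum of $|X|$ over a $(c/D')$-net. The net has at most $(CD')^{2d}$ points. A union bound gives
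\[
\sup|X|\le C\sqrt{v'D'^sd\log(2D')}
\]
except with probability $(2D')^{-4d}$.

In general, split $\Phi$ into independent blocks, the $l$-th containing the degrees in $((l-1)D,lD]$, with degree $0$ in the first. The $l$-th block has variance at most $2^{1-l}v$. Apply the polynomial case with $D'=lD$. Then sum the bounds and the failure probabilities over $l\ge1$ and $s$.
\end{proof}

\end{document}
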